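\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thr}{Theorem}[section]
\newtheorem{lem}[thr]{Lemma}
\newtheorem{prop}[thr]{Proposition}
\newtheorem{cor}[thr]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thr]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\KR}{KR}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\He}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathbf T}

\begin{document}

\title{$W$-graphs for affine symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which irreducible representations of the affine Hecke algebra of $GL_n$ are carried by $W$-graphs, and construct a $W$-graph for each of them. They are the products of modules of rectangular shape whose parameters satisfy an explicit degree condition. The same method proves Kashiwara's conjecture on the crystals of good modules for quantum affine algebras of types $A$ and $D$.
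\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be a Coxeter group. A $W$-graph, in the sense of Kazhdan and Lusztig \cite{KL}, describes a representation of the Hecke algebra of $W$ by means of data that do not involve the parameter $q$. Gyoja \cite{Gyo} proved that every irreducible representation has such a description when $W$ is a finite Weyl group, and he observed that there are representations in affine type $A$ that have none. This leaves the problem of deciding which representations of an affine Hecke algebra come from $W$-graphs, and of constructing the graphs when they exist.

For the finite symmetric groups, the $W$-graph ideals of Howlett and Nguyen \cite{HN} give a recursive construction that takes place inside the Specht module itself, and Nguyen \cite{Ngu} has shown that there are no admissible cells other than those of Kazhdan and Lusztig. For the affine symmetric groups several families of finite $W$-graphs are known. Some are quotients of Lusztig's periodic $W$-graphs \cite{Lper,VV}, and Kim and Pylyavskyy \cite{KP} have given combinatorial constructions for two-row shapes. Others come from Specht modules of rectangular shape, whose $W$-graphs have the cyclic symmetry found by Rhoades \cite{Rho}. As far as we know, no classification has been proposed.

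We solve the problem for the affine Hecke algebra of $GL_n$, where $n\ge3$. An irreducible module is carried by a $W$-graph if and only if it is induced from modules of rectangular shape and the parameters attached to each rectangle are the roots of a polynomial of a special kind, which we call \emph{tame}. The answer is closely related to Tadi\'c's description \cite{Tad} of the unitary dual of $p$-adic $GL_n$, and unitarity is used in the proof. The graphs are obtained recursively. We do not obtain a closed formula for their edge weights, and we do not treat the other affine Weyl groups.

There is a parallel question for quantum affine algebras, since most of their finite-dimensional irreducible modules have no crystal base. The exceptions are expected to be accounted for by tensor products of Kirillov--Reshetikhin modules. In particular, a conjecture attributed to Kashiwara says that the crystal of every good module is a tensor product of Kirillov--Reshetikhin crystals (see \cite{K02,HKOTT}). We prove the statement about modules in all simply-laced types, and the statement about crystals in types $A$ and $D$.

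Several ideas in the proofs are borrowed. When the parameters do not depend on $q$, the construction is essentially Kashiwara's construction of global bases in tensor products \cite{K02}. The deformation argument in Section~\ref{comp} is the classical one for complementary series, and the inequalities in Section~\ref{bound} were suggested by Bernstein's inequalities for unitary representations \cite{Ber}.

The paper is arranged as follows. Section~\ref{hecke} contains the basic definitions. Tame polynomials are introduced in Section~\ref{tame}, where the main theorem is stated, and Section~\ref{example} gives an example. In Section~\ref{quantum} we collect the known results on quantum affine algebras that we need. The conditions of the theorem are shown to be necessary in Section~\ref{bound} and sufficient in Sections \ref{comp} and~\ref{construct}. Kashiwara's conjecture is the subject of Section~\ref{good}.

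\section{Affine Hecke algebras and $W$-graphs}\label{hecke}

Let $K=\C(q)$ and $\xi=q+q^{-1}$. The automorphism of $K$ with $q\mapsto q^{-1}$ is called \emph{bar}. We embed $K$ in the algebraically closed field $\K$ of Puiseux series in $q$, whose valuation is normalized by $\val q=1$.

For $n\ge3$, let $W$ be the Coxeter group of type $\widetilde A_{n-1}$, with simple reflections indexed by $\Z/n\Z$. The affine Hecke algebra $\He_n$ of $GL_n$ is generated over $K$ by elements $T_i$, for $i\in\Z/n\Z$, and an invertible element $\omega$. The defining relations are the braid relations of $W$ together with
\[
(T_i-q)(T_i+q^{-1})=0,\qquad \omega T_i\omega^{-1}=T_{i+1}.
\]
For $n=2$ the braid relations are omitted, and $\He_1=K[\omega^{\pm1}]$. Modules are finite-dimensional unless we say otherwise.

\begin{defn}
An $\He_n$-module over $K$ is \emph{carried by a $W$-graph} if it has a basis $V$ in which the matrix of $\omega$ has entries in $\C$ and
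\begin{equation}\label{wg}
T_iv=\begin{cases}-q^{-1}v&\text{if $i\in\tau(v)$,}\\
qv+\sum_{v'\in V,\ i\in\tau(v')}\mu(v',v)v'&\text{if $i\notin\tau(v)$,}\end{cases}
\end{equation}
for some colours $\tau(v)\subseteq\Z/n\Z$ and edge weights $\mu(v',v)\in\C$.
\end{defn}

Every finite $W$-graph gives rise to such a module: one takes the disjoint union of its $n$ rotations and lets $\omega$ permute them. Note that the vertices whose colours contain $i$ span the $(-q^{-1})$-eigenspace of $T_i$.

The elements $Y_1=\omega T_{n-1}^{-1}\cdots T_1^{-1}$ and $Y_{i+1}=T_iY_iT_i$ commute, and $Y_1\cdots Y_n=\omega^n$. They give the usual embedding of $\He_n\otimes\He_{n'}$ in $\He_{n+n'}$, and we write $M\times M'$ for the module induced from $M\otimes M'$.

Let $\lambda$ be a rectangle with $r$ rows and $c$ columns, let $n=rc$, and let $z\in\K^\times$. We extend the Specht module of shape $\lambda$ to an $\He_n$-module $S_\lambda(z)$ over $\K$ by letting $\omega$ act as $zq^{r-c}T_1\cdots T_{n-1}$. Our convention is that each $T_i$ acts as $q$ when $r=1$. Thus $\omega^n$ acts as $z^n$, and the eigenvalues of the $Y_i$ lie in $zq^{\Z}$. These modules correspond to the Speh representations.

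\section{Tame polynomials}\label{tame}

\begin{defn}
A polynomial $t^m+a_1t^{m-1}+\dots+a_m$ is \emph{tame} if $a_m\ne0$ and each $a_k$ is an element of $\C[\xi]$ of degree at most $\min(k,m-k)$.
\end{defn}

By the theory of Newton polygons, it is equivalent to require that the coefficients lie in $\C[\xi]$, that $a_m\in\C^\times$, and that all the roots have valuation in $[-1,1]$. The valuations of the roots then have sum zero. Tameness is unaffected if all the roots are negated or inverted.

\begin{thr}\label{main}
Let $n\ge3$, and let $M$ be an absolutely irreducible $\He_n$-module over $K$. Then $M$ is carried by a $W$-graph if and only if
\begin{equation}\label{prod}
\K\otimes M\cong S_{\lambda_1}(z_1)\times\dots\times S_{\lambda_m}(z_m),
\end{equation}
where the $\lambda_k$ are rectangles and $Q_\lambda(t)=\prod_{\lambda_k=\lambda}(t-z_k)$ is tame for each rectangle $\lambda$ that occurs. If, in addition, each $Q_\lambda$ lies in $\Z[\xi][t]$ and has constant term $\pm1$, then the edge weights can be taken to be integers.
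\end{thr}

We shall also see that every composition factor, over $\K$, of a module carried by a $W$-graph has the form \eqref{prod} with $|\val z_k|\le1$.

\begin{cor}\label{mono}
Suppose further that all eigenvalues of the $Y_i$ on $M$ lie in $\C^\times q^\Z$. Then $M$ is carried by a $W$-graph if and only if \eqref{prod} holds with all $z_k\in\C^\times$.
\end{cor}

\begin{proof}
The only possible roots of a tame $Q_\lambda$ are $c$ and $cq^{\pm1}$, with $c\in\C^\times$. Since $Q_\lambda$ is fixed by bar, $cq$ is a root if and only if $cq^{-1}$ is. But $S_\lambda(cq)\times S_\lambda(cq^{-1})$ is reducible, as is well known (see \cite{Tad}, or (Q1) below). So neither root occurs.
\end{proof}

\begin{rem}
By \cite{Tad,BM}, the irreducible unitary modules for real $q>1$ are the products \eqref{prod} in which the parameters attached to each rectangle are permuted by inversion in the unit circle and satisfy $q^{-1}<|z_k|<q$. The modules of Corollary~\ref{mono} with $|z_k|=1$ are those of Arthur type. The remaining tame polynomials play the role of the complementary series.
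\end{rem}

\section{An example}\label{example}

Let $n=3$, and let $\alpha_\pm$ and $\delta_\pm$ be four arbitrary complex numbers. Take six vertices $a_i,b_i$, where $i\in\Z/3\Z$, with $\tau(a_i)=\{i\}$ and $\tau(b_i)=\{i-1,i+1\}$. Let $\omega$ add $1$ to each subscript, and put
\begin{gather*}
\mu(a_{i\pm1},a_i)=\alpha_\pm,\qquad \mu(b_{i\pm1},b_i)=-\alpha_\pm,\qquad\mu(b_{i\pm1},a_i)=\delta_\pm,\\
\mu(a_i,b_i)=1,\qquad\mu(b_i,a_i)=1-\alpha_+\alpha_-.
\end{gather*}
A direct calculation shows that \eqref{wg} satisfies $T_1T_2T_1=T_2T_1T_2$. The other braid relations follow on conjugating by $\omega$.

The vector $b_0$ generates the module and spans the common $(-q^{-1})$-eigenspace of $T_1$ and $T_2$. Hence the module has the same composition factors as a principal series $S_{(1)}(z_1)\times S_{(1)}(z_2)\times S_{(1)}(z_3)$. The traces of $Y_1^{\pm1}$ on a principal series are $2\sum_kz_k^{\pm1}$. Computing them from the graph, we find that
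\[
Q_{(1)}(t)=t^3-(\alpha_+^2+\delta_-+\alpha_-\xi)\,t^2+(\alpha_-^2+\delta_++\alpha_+\xi)\,t-1 .
\]
Every tame cubic with constant term $-1$ arises in this way. Observe that the $z_k$ are usually irrational algebraic functions of $q$, even when the edge weights are integers.

\section{Quantum affine algebras}\label{quantum}

Let $U$ be a quantum affine algebra of untwisted simply-laced type, without the degree operator. Its generators are $E_i,F_i,K_i^{\pm1}$, for $i\in I=\{0\}\cup I_0$. We use the coproduct and the conventions for lower crystal bases of \cite{K91}. All modules are of type~$1$, and weights are classical weights, with Euclidean length $|\mu|$.

For each $i\in I$, a module is a direct sum of \emph{$i$-strings}. An $i$-string has a basis $v_r=F_i^{(r)}v_0$, where $0\le r\le b$ and $E_iv_0=0$, and we call $v_0$ and $v_b$ its \emph{ends}. The Kashiwara operators $\widetilde E_i$ and $\widetilde F_i$ take $v_r$ to $v_{r-1}$ and $v_{r+1}$. By a \emph{word} we mean a product of Kashiwara operators. We also use the operators
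\[
\T_iv_r=(-1)^rq^{r(b-r+1)}v_{b-r},\qquad S_iv_r=(-1)^pq^{p(b-p+1)}v_{b-r},
\]
where $p=\min(r,b-r)$. The first is Lusztig's symmetry \cite[Chapter 5]{Lbook}. On the weight space of $\mu$ we have $\T_i=S_i$ if $\langle\mu,\alpha_i\rangle\ge0$, and $\T_i=(-q)^{|\langle\mu,\alpha_i\rangle|}S_i$ otherwise. The operator $S_i$ interchanges the two ends of each string.

A \emph{lattice} is the span of a basis of weight vectors over the ring of scalars of nonnegative valuation. It is a \emph{crystal lattice} if it is preserved by the Kashiwara operators, and we call it \emph{stable} if it is preserved by all the $S_i$. A crystal lattice is compatible with the decomposition into strings, and is therefore stable.

\begin{defn}
Let $k$ be $\Z$ or $\C$. A module is \emph{based over $k$} if it has a basis of weight vectors that spans a crystal lattice and in which all the $E_i^{(r)}$ and $F_i^{(r)}$ have entries in $k[\xi]$.
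\end{defn}

Suppose that $M$ is irreducible over $\K$, with highest weight $\lambda$, and let $j\in I_0$. The \emph{$j$-th edge} of $M$ is $\bigoplus_{r\ge0}M_{\lambda-r\alpha_j}$. It is a module for the copy of $U_q(\widehat{\mathfrak{sl}}_2)$ attached to $j$. By \cite{Beck}, the Chevalley generators of this copy are $E_j,F_j$ and the conjugates of a pair $E_i,F_i$ by a braid operator $\T_w$. Here $w\alpha_i=\delta-\alpha_j$, and no root crossed by a reduced expression for $w$ has classical part $\pm\alpha_j$.

If $\mu$ is a weight of the edge and $\gamma\ne\alpha_j$ is a positive root, then $\mu+\gamma$ is not a weight of $M$. So each weight space met in following $w$ consists of ends of strings. Thus $\T_w$ and the corresponding product $S_w$ differ on $M_{w^{-1}\mu}$ by a power of $-q$ whose exponent is linear in $\mu$. After a rescaling that does not depend on $M$, the generators therefore act on the edge as
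\begin{equation}\label{edge}
e_1=E_j,\quad f_1=F_j,\quad e_0=S_wE_iS_w^{-1},\quad f_0=S_wF_iS_w^{-1}.
\end{equation}
In these formulas $S_w^{\pm1}$ act as products of divided powers. We write $V_b(z)$ for the $U_q(\widehat{\mathfrak{sl}}_2)$-module that consists of a single $1$-string $v_0,\dots,v_b$, with $e_0=zf_1$ and $f_0=z^{-1}e_1$.

We shall use the following known results.

\begin{itemize}
\item[(Q1)] Each edge of an irreducible module $M$ is irreducible, and so is a tensor product of modules $V_b(z)$ that are unique up to order \cite{CP91,CPbook}. The factors $V_b(z)$ and $V_b(q^2z)$ cannot both occur. We call the resulting triples $(j,b,z)$ the \emph{parameters} of $M$. They are equivalent to its Drinfeld polynomials, and so determine $M$. The Kirillov--Reshetikhin module $\KR^{j,b}(z)$ is the irreducible module with the single parameter $(j,b,z)$, and it is obtained from $\KR^{j,b}(1)$ by multiplying $E_0$ by $z$ and $F_0$ by $z^{-1}$. In general, $M$ is the composition factor of highest weight in the tensor product, taken in any order, of the modules $\KR^{j,b}(z)$ given by its parameters.

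\item[(Q2)] A tensor product of Kirillov--Reshetikhin modules is irreducible unless it has two factors $\KR^{j,b}(z)$ and $\KR^{j',b'}(z')$ for which either $|\val(z/z')|\ge3$, or else $(j,b)=(j',b')$ and $z/z'=q^{\pm2}$. Indeed, reducibility is detected by pairs of factors \cite{Her}, and for a pair it requires $z/z'=\pm q^{\pm e}$ with $e\ge2+|b-b'|+\operatorname{dist}(j,j')$; see \cite{Cha,FO}.

\item[(Q3)] In types $A$ and $D$, the module $\KR^{j,b}(1)$ is defined over $\Q(q)$ and has a crystal base $B^{j,b}$, at least up to signs. It also has a polarization, for which the crystal base is orthonormal modulo $q$ \cite{KKM,OS}. Every tensor product of the $B^{j,b}$ is connected and \emph{simple} \cite{AK,Oka}. This means that it has just one element of the highest weight $\lambda$, and that all its extremal elements have weight conjugate to $\lambda$. An element is \emph{extremal} if each of its translates under the Weyl group action of \cite{K94} lies at an end of its $i$-string, for all $i\in I$.
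\end{itemize}

In type $A$ the module $\KR^{j,b}(1)$ is irreducible over $U_q(\mathfrak{sl}_N)$, and its canonical basis makes it based over $\Z$. To see this, note that the crystal lattice is unique up to a scalar \cite{K91}. The evaluation formulas express $E_0$ and $F_0$ as root vectors multiplied by Cartan elements and signed powers of $q$, so their divided powers have entries in $\Z[q^{\pm1}]$. These entries are fixed by bar because the parameter is.

Finally, we recall Schur--Weyl duality \cite{CP96,Lap}. Let $U=U_q(\widehat{\mathfrak{sl}}_N)$ with $N>n$, and let $M$ be an $\He_n$-module. For each composition $\mu$ of $n$ with $N$ nonnegative parts, let $M_\mu$ be the common $(-q^{-1})$-eigenspace of the generators $T_s$ of the Young subalgebra of type $\mu$. Then $\F(M)=\bigoplus_\mu M_\mu$ is a $U$-module. For $i\ne0$, the operators $E_i$ and $F_i$ transfer one letter between blocks $i$ and $i+1$, by applying the bar-invariant relative antisymmetrizer of the block that grows. The operators for $i=0$ are obtained by rotating the blocks with a power of $\omega$.

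\begin{itemize}
\item[(Q4)] The functor $\F$ is an equivalence onto the category of $U$-modules whose weights are compositions of $n$. Up to signs in the parameters and the order of the factors, it takes $\times$ to $\otimes$ and takes $S_\lambda(z)$ to $\KR^{j,b}(z^{\pm1})$, where $j$ and $b$ are the sides of $\lambda$. The exponent $\pm1$ depends only on conventions. On $M_{(1^n,0,\dots,0)}=M$ we have $T_i=q-F_iE_i$ for $1\le i<n$.

\item[(Q5)] For $i\neq0$, the operator $S_i$ acts on $M_\mu$ as $\pm q^{\min(\mu_i,\mu_{i+1})}\overline{T_w}$. Here $w$ is the permutation that interchanges blocks $i$ and $i+1$, and $\overline{T_w}$ is the product of the $T_s^{-1}$ along a reduced expression for $w$ \cite[Section 6]{CKM}.
\end{itemize}

\section{Bounding the parameters}\label{bound}

We first compute the eigenvalues of a translation.

\begin{lem}\label{eigen}
The eigenvalues of $\T_0\T_1$ on $\bigotimes_kV_{b_k}(z_k)$ are
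\[
\pm\prod_kz_k^{2r_k-b_k}q^{2r_k(b_k-r_k+1)}\qquad(0\le r_k\le b_k),
\]
the one displayed occurring in weight $\sum_k(b_k-2r_k)$.
\end{lem}

\begin{proof}
In $V_b(z)$ the $0$-string begins at $v_b$, and $f_0^{(r)}v_b=z^{-r}v_{b-r}$. This gives the result when there is one factor.

On a tensor product of two modules, $\T_i$ is the product of $\T_i\otimes\T_i$ and a unipotent operator \cite[5.3.4]{Lbook}. The nonidentity terms of this operator change the weight of the first factor by positive multiples of $\varepsilon\alpha_i$, where the sign $\varepsilon$ does not depend on $i$. Now $\alpha_0=-\alpha_1$ as classical weights, and conjugation by $\T_1\otimes\T_1$ negates weights. So in $\T_0\T_1$ the two unipotent operators change the weight of the first factor in the same direction. Hence $\T_0\T_1$ is block triangular with diagonal part $\T_0\T_1\otimes\T_0\T_1$, and the result follows by induction.
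\end{proof}

\begin{thr}\label{necessary}
Let $U$ be of any simply-laced type. An irreducible $U$-module over $\K$ that has a stable lattice is a tensor product of modules $\KR^{j,b}(z)$ with $|\val z|\le1$. In particular, this holds for every irreducible module with a crystal base.
\end{thr}

\begin{proof}
Let $L$ be the lattice. On a weight space consisting of ends of $i$-strings we have $S_i^2=1$. So the operator $S_w$ in \eqref{edge} maps $L_{w^{-1}\mu}$ onto $L_\mu$ for each weight $\mu$ of the edge. It follows that $L$ meets each edge in a lattice that is stable for $U_q(\widehat{\mathfrak{sl}}_2)$.

Write an edge as $\bigotimes_kV_{b_k}(z_k)$, and put $c_k=\val z_k$. Since $\T_0\T_1$ preserves a lattice, its eigenvalues have nonnegative valuation. On the highest weight space it equals $S_0S_1$ and has inverse $S_1S_0$, so that $\sum_kb_kc_k=0$. Now apply Lemma~\ref{eigen} with $r_k=b_k$ for one value of $k$ and $r_l=0$ for $l\ne k$. The resulting eigenvalue has valuation
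\begin{equation}\label{ineq}
2b_k(c_k+1),
\end{equation}
and so $c_k\ge-1$.

The involution that interchanges $e_i$ and $f_i$ leaves the $S_i$ unchanged, reverses tensor products and takes $V_b(z)$ to $V_b(z^{-1})$. Hence $c_k\le1$ as well. By (Q1) and (Q2), the tensor product given by the parameters of the module is irreducible, and so it is the module itself.
\end{proof}

For an irreducible module, let $Q_{j,b}(t)$ be the product of $t-z$ over its parameters of the form $(j,b,z)$.

\begin{prop}\label{istame}
Let $M$ be an absolutely irreducible $U$-module over $K$. Suppose that it has a basis of weight vectors in which the $E_i$ and $F_i$ have entries in $\C[\xi]$, while the $S_i$ have entries in $\C[q]$ and are invertible over $\C[q^{\pm1}]$. Then all the polynomials $Q_{j,b}$ are tame.
\end{prop}

\begin{proof}
The roots have valuation in $[-1,1]$ by Theorem~\ref{necessary}. On each edge $\T_0\T_1$ is invertible over $\C[q^{\pm1}]$, so its eigenvalues are units in the integral closure of that ring. Comparing $r_k=0$ with $r_k=1$ in Lemma~\ref{eigen}, we see that each root $z_k$ is such a unit.

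Since $M$ is defined over $K$, the uniqueness in (Q1) shows that $Q_{j,b}$ has coefficients in $K$. The coefficients therefore lie in $\C[q^{\pm1}]$, and the constant term is a unit. Twisting by bar preserves \eqref{edge}, reverses tensor products and applies bar to the parameter of $V_b(z)$. As $M$ is isomorphic to its twist, the coefficients are fixed by bar. In particular the constant term lies in $\C^\times$.
\end{proof}

A based module satisfies the hypotheses on the basis in this proposition, because $\T_i^{\pm1}$ are $\Z[q^{\pm1}]$-combinations of products of divided powers. The next lemma shows that a $W$-graph gives such a basis too.

\begin{lem}\label{cross}
Let $x$ be a $\C[q]$-combination of vertices of a $W$-graph whose colours contain $1,\dots,k-1$, where $1\le k<n$. Then $qT_1^{-1}\cdots T_k^{-1}x$ is a $\C[q]$-combination of vertices whose colours contain $2,\dots,k$.
\end{lem}

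\begin{proof}
The assertion about colours follows from the braid relations. For the assertion about coefficients we may assume that $x$ is a vertex. If $k\in\tau(x)$ then the result is $\pm q^{k+1}x$. Otherwise $T_k^{-1}x=q^{-1}x+y$, where $y$ is a $\C$-combination of vertices, and the term $q^{-1}x$ contributes $\pm q^{k-1}x$. When $k=1$ there is nothing more to prove. When $k>1$, the generators $T_1,\dots,T_{k-2}$ commute with $T_k$, so they act on $y$ as $-q^{-1}$, and induction on $k$ applies to $y$.
\end{proof}

Now suppose that $M$ is carried by a $W$-graph. Each weight space of $\F(M)$ has a basis of vertices. By \eqref{wg}, applying bar to the matrix of $T_s$ gives the matrix of $T_s^{-1}$. Hence the $E_i$ and $F_i$ have entries in $\C[\xi]$.

To interchange two blocks, we pass the letters of the smaller block across the larger one, one at a time. By (Q5) and Lemma~\ref{cross}, or its mirror image, $S_i$ has entries in $\C[q]$ for $i\ne0$, and it is clearly invertible over $\C[q^{\pm1}]$. The same holds for $S_0$, since the matrix of $\omega$ is constant.

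Thus $\F(M)$ has a stable lattice, and so does each composition factor of $\K\otimes\F(M)$. Theorem~\ref{necessary} and (Q4) give the statement about composition factors made after Theorem~\ref{main}. Together with Proposition~\ref{istame}, they prove that the conditions of Theorem~\ref{main} are necessary.

\section{Complementary series}\label{comp}

In this section $U$ has type $A$ or $D$. Fix pairs $(j_k,b_k)$ for $1\le k\le m$, and divide the indices into classes by putting $k$ and $l$ together when $(j_k,b_k)=(j_l,b_l)$. Let $Z=\Z[z_1^{\pm1},\dots,z_m^{\pm1}]$, and let $R$ be the subring of polynomials that are symmetric in each class of variables. Put
\[
M(z)=\bigotimes_k\KR^{j_k,b_k}(z_k),
\]
with highest weight vector $u$. Let $\Pi$ be the set of points in $[-1,1]^m$ whose coordinates have sum zero on each class.

For $x\in U$, let $\langle x\rangle$ be the coefficient of $u$ in $xu$. This is a Laurent polynomial in $z$, and by (Q1) it is symmetric in each class. On a given weight space a word acts as an element of $U$ that does not depend on $z$, so the notation applies to words as well.

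Write $a^*$ for the result of conjugating the coefficients of $a\in\K$. The fixed field of $*$ is real closed. We extend $*$ to the anti-automorphism of $U$ that defines polarizations:
\[
E_i^*=q^{-1}K_i^{-1}F_i,\qquad F_i^*=q^{-1}K_iE_i,\qquad K_i^*=K_i .
\]
Call $z\in(\K^\times)^m$ \emph{Hermitian} if $|\val z_k|<1$ for all $k$ and the map $a\mapsto1/a^*$ preserves the multiset of coordinates in each class.

\begin{lem}\label{unitary}
If $z$ is Hermitian, then $(xu,yu)=\langle x^*y\rangle$ defines a positive definite Hermitian form on $M(z)$. Moreover, $\val(xu,xu)\ge0$ for every word $x$.
\end{lem}

\begin{proof}
If all $z_kz_k^*=1$, the product of the polarizations in (Q3) is an invariant positive definite form, and it is given by the stated formula. Such points are Zariski dense, and it follows that $\langle x^*\rangle(z)=\langle x\rangle(1/z^*)^*$ identically. So $\langle x^*y\rangle$ is a Hermitian form on $U$ whenever $z$ is Hermitian. By (Q2) the module $M(z)$ is irreducible, so the radical of this form is the annihilator of $u$.

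Arrange the coordinates with $z_kz_k^*\ne1$ in pairs $(a,1/a^*)$, and replace each $a$ by $a(1-t+t/|a|)$, where $|a|^2=aa^*$ and $0\le t\le1$. This gives a semialgebraic path of Hermitian points that ends at a point of the kind first considered. On the span of the monomials of length at most $\dim M(z)$ in the generators of $U$, the form has constant rank along the path. Its signature is therefore constant, and positivity follows.

Distinct isotypic components for $E_i,F_i$ are orthogonal, and in each $i$-string $(v_r,v_r)/(v_0,v_0)\in1+q\Z[q]$. The valuation of a sum of positive elements is the least of their valuations. So a Kashiwara operator cannot decrease $\val(v,v)$.
\end{proof}

The following maximum principle extends such estimates to points that are not Hermitian.

\begin{lem}\label{max}
Let $f=\sum_\gamma a_\gamma z^\gamma$ be a Laurent polynomial over $\K$ such that $\val f(z)\ge0$ at all Hermitian points. Then $\val a_\gamma+\gamma\cdot c\ge0$ for all $\gamma$ and all $c\in\Pi$.
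\end{lem}

\begin{proof}
Pair the indices within each class, leaving at most one over. Give each pair the coordinates $(\eta q^s,q^{-s}/\eta^*)$, where $\eta\in\C^\times$ and $s\in(-1,1)$ is rational, and give each remaining index a complex number of modulus $1$. The resulting point is Hermitian.

Fix the numbers $s$, and let $c$ be the vector of valuations. The leading coefficients of these points are Zariski dense in $(\C^\times)^m$, so we may choose them to make $\val f(z)=\min_\gamma(\val a_\gamma+\gamma\cdot c)$. Thus the inequalities hold for all such $c$, and hence on their closed convex hull. At a vertex of $\Pi$, each class has equally many coordinates $1$ and $-1$ and at most one other coordinate, which is $0$. So the hull is $\Pi$.
\end{proof}

\section{Constructing the $W$-graph from tame polynomials}\label{construct}

We keep the notation of Section~\ref{comp} and assume that $U$ has type $A$. The construction uses the same recursion twice, so we first describe it in general.

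Let $\Lambda$ be one of the rings $Z$, $\Z$, $\C$, and let $M$ be a module for the divided powers that is free of finite rank over $\Lambda((q))$, with highest weight vector $u$. The nonzero quantum integers are invertible in $\Lambda((q))$, so the Kashiwara operators are defined. Let $L$ be a $\Lambda[[q]]$-submodule that is graded by weights, contains $u$, is preserved by the Kashiwara operators, and satisfies $M=\bigcup_pq^{-p}L$.

A \emph{descending monomial} is a vector obtained from $u$ by applying a sequence of divided powers, none of which increases the length of the weight. Let $\Gamma$ be the $\Lambda$-module of those $\Lambda[\xi]$-combinations of descending monomials that lie in $L$.

\begin{lem}\label{step}
Suppose that $\Gamma_\nu\to L_\nu/qL_\nu$ is onto whenever $|\nu|>|\mu|$. Let $g\in\Gamma_\mu$ and $0\le s\le\langle\mu,\alpha_i\rangle$, and let $g_0$ be the component of $g$ in the kernel of $E_i$. Then $F_i^{(s)}g\in\Lambda[\xi]\Gamma$, and some $g'\in\Gamma$ is congruent to $F_i^{(s)}g_0$ modulo $qL$. The same holds with $E_i,F_i,\alpha_i$ replaced by $F_i,E_i,-\alpha_i$.
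\end{lem}

\begin{proof}
Put $\ell=\langle\mu,\alpha_i\rangle$, and let $M^{\ge\ell}$ and $M^{>\ell}$ be the sums of the $i$-strings with $b\ge\ell$ and with $b>\ell$. We prove the lemma, together with the assertion that $g'$ can be chosen in $M^{\ge\ell}$, by downward induction on $\ell$.

Let $\nu=\mu-s\alpha_i$ and $L'=L_\nu\cap M^{>\ell}$. Then
\[
L'=\bigoplus_{r\ge1}F_i^{(s+r)}(L_{\mu+r\alpha_i}\cap\ker E_i).
\]
The weights $\mu+r\alpha_i$ are longer than $\mu$. By the hypothesis and induction, $\Gamma\cap L'$ maps onto $L'/qL'$.

The vector $F_i^{(s)}(g-g_0)$ lies in $q^{-p}L'$ for some $p\ge0$. Subtracting an element of $\xi^p(\Gamma\cap L')$ moves it into $q^{-p+1}L'$. Continuing in this way, we find $h\in\Lambda[\xi](\Gamma\cap L')$ such that $F_i^{(s)}(g-g_0)-h\in qL'$. Since $F_i^{(s)}g_0\in L$, the vector $g'=F_i^{(s)}g-h$ has the required properties.
\end{proof}

We first apply the lemma with the $z_k$ regarded as indeterminates. Take $\Lambda=Z$ and $M=M(z)$, and let $L$ be spanned by the tensor products of the canonical bases of the factors. Then $L/qL$ is a free $Z$-module on $B=\bigotimes_kB^{j_k,b_k}$. Since $B$ is connected, for each $b\in B$ there is a word $x_b$ such that $x_bu$ is congruent modulo $qL$ to $b$ times a signed monomial in $z$. For the highest element we take the empty word. The next proposition and its proof are adapted from \cite[Section 8]{K02}.

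\begin{prop}\label{universal}
For each $b\in B$ there is a unique $G_b\in\Gamma$ with $G_b\equiv x_bu$ modulo $qL$. The free module $\bigoplus_bR[\xi]G_b$ is preserved by the divided powers, and is spanned over $R[\xi]$ by the descending monomials.
\end{prop}

\begin{proof}
We show by downward induction on $|\mu|$ that $\Gamma_\mu\to L_\mu/qL_\mu$ is onto. Let $b\in B_\mu$. Because $B$ is simple, a sequence of reflections, each taking one end of a string to the other, carries $b$ either to the highest element or to an element in the interior of a string. In the second case the end of that string has a longer weight. In both cases Lemma~\ref{step} lifts the elements of the sequence to $\Gamma$, one after another, finishing with $b$.

Let $\Delta$ be the $Z[\xi]$-span of all the vectors obtained from $u$ by applying divided powers. We claim that $\Delta\cap qL=0$. Grade $M(z)$ by the affine weights of its factors, giving $z_k$ the weight $\delta$ in the $k$-th factor. Composing the bar operators of the factors with the quasi-$R$-matrix gives a semilinear operator $\Psi$ that commutes with the $E_i$, $F_i$ and $z_k$ \cite[4.1, 27.3]{Lbook}. It is defined on a completion of $M(z)$, and is unitriangular for the order given by the partial sums of the affine weights. Moreover $\Psi u=fu$, where $f$ is a power series in ratios of the $z_k$ with constant term $1$.

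The operator $f^{-1}\Psi$ is still unitriangular, and it fixes every element of $\Delta$. Hence an extreme homogeneous component of a nonzero element of $\Delta$ has coordinates that are bar-invariant Laurent polynomials in $q$. These cannot all lie in $qZ[[q]]$, and the claim follows.

So $\Gamma\cong L/qL$, which defines the $G_b$. Given an element of $\Delta$, we can subtract an element of $Z[\xi]\Gamma$ to bring it into $qL$. Hence $\Delta=Z[\xi]\Gamma=\bigoplus_bZ[\xi]G_b$.

For generic $z$, permuting the variables within classes does not change the isomorphism type of $(M(z),u)$. These permutations therefore act semilinearly on $M$, commuting with $U$ and fixing the basis $(x_bu)$ of $L$. They preserve $\Gamma$, and so fix each $G_b$. Thus the matrices of the divided powers have entries in $R[\xi]$. Finally, $Z$ is free over $R$, so the spanning statement over $Z[\xi]$ implies the one over $R[\xi]$.
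\end{proof}

When the $z_k$ are specialized to the roots of tame polynomials, the $G_b$ need not span a crystal lattice any longer. The following estimate is what allows us to correct them.

\begin{lem}\label{det}
Let $y_1,\dots,y_d$ be words such that the $y_lu$ have weight $\mu$, where $d=|B_\mu|$, and let $D(z)$ be the determinant of these vectors relative to the $G_b$. Then $\val D(z)\ge0$ whenever $\val z\in\Pi$.
\end{lem}

\begin{proof}
Let $P(z)$ be the Gram determinant of the $G_b$ of weight $\mu$ for the product of the polarizations, regarded as a pairing between $M(z^{-1})$ and $M(z)$. Both $D$ and $P$ are Laurent polynomials in $z$ over $\Q(q)$, and $P\equiv1$ modulo $q$.

If all $|\val z_k|<1$, then $M(z)$ and $M(z^{-1})$ are irreducible. They are therefore generated by $u$, so that the $G_b$ specialize to bases and $P(z)\ne0$. By Kapranov's theorem \cite[Theorem 3.1.3]{MS}, a single term of $P$ has the least valuation throughout this region. Taking $\val z=0$ shows that it is the constant term. So $\val P(z)=0$ in the region.

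At a Hermitian point, $P(z)$ is also the Gram determinant of the $G_b$ for the form of Lemma~\ref{unitary}, since the $G_b$ are $R[\xi]$-combinations of descending monomials. The Gram determinant of the $y_lu$ is then $D(z)D(z)^*P(z)$, and it has nonnegative valuation by that lemma and the Cauchy--Schwarz inequality. Hence $\val D(z)\ge0$ at all Hermitian points, and Lemma~\ref{max} completes the proof.
\end{proof}

\begin{thr}\label{exist}
Let $k$ be $\Z$ or $\C$. Suppose that the $z_l$ in each class are the roots of a tame polynomial in $k[\xi][t]$ whose constant term is a unit of $k$, and that $M(z)$ is irreducible. Then $M(z)$ is obtained by extension of scalars from a module that is based over $k$.
\end{thr}

\begin{proof}
Evaluation at $z$ is a homomorphism $R\to k[\xi]$. Applying it to Proposition~\ref{universal} gives a free $k[\xi]$-module $\Delta$ that is preserved by the divided powers and spanned by the descending monomials. The natural map $\K\otimes\Delta\to M(z)$ is onto, and so is an isomorphism.

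Take $\Lambda=k$ and $M=k((q))\otimes\Delta$, and let $L$ be the $k[[q]]$-span of the vectors $xu$, where $x$ runs through all words. On each weight space the divided powers are $k((q))$-combinations of words, so $M=\bigcup_pq^{-p}L$. Since $\val z\in\Pi$, Lemma~\ref{det} shows that any $d$ elements of $L_\mu$ have determinant in $k[[q]]$, where $d$ is the rank of $\Delta_\mu$. In the present case $\Gamma=\Delta\cap L$.

We prove by downward induction on $|\mu|$ that $\Gamma_\mu$ has a $k$-basis which is also a $k[\xi]$-basis of $\Delta_\mu$ and a $k[[q]]$-basis of $L_\mu$. Assume this for longer weights. Applying Lemma~\ref{step} to one factor at a time, we see that every descending monomial of weight $\mu$ lies in $k[\xi]\Gamma$. So $\Gamma_\mu$ spans $\Delta_\mu$.

The determinant of any $d$ elements of $\Gamma_\mu$ lies in $k[\xi]\cap k[[q]]=k$. By Cramer's rule, $\Gamma_\mu$ is therefore a free $k$-module of rank $d$. A basis of it spans $\Delta_\mu$, and so its determinant is a unit of $k$. A second application of Cramer's rule shows that this basis spans $L_\mu$, and the induction is complete. The union of these bases has the required properties.
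\end{proof}

It remains to pass from a based module to a $W$-graph.

\begin{prop}\label{tograph}
Let $n\ge3$. If $\F(M)$ is based over $k$, then $M$ is carried by a $W$-graph with edge weights in $k$.
\end{prop}

\begin{proof}
Identify $M$ with the weight space of $\mu=(1^n,0,\dots,0)$, and let $V$ be the $k$-span of its basis. A matrix over $k[\xi]$ that preserves the crystal lattice has entries in $k$.

Up to sign, $\omega$ and $\omega^{-1}$ are composites of Chevalley generators, each of which moves a single letter into an empty block. Each of these acts along strings with $b=1$, where it equals a Kashiwara operator. So $\omega V=V$.

For $1\le i<n$, the $i$-strings through $\mu$ have $b=0$ or $b=2$. On the weight space of $\mu+\alpha_i$ we have $F_i=\widetilde F_i$, so the image of $F_i$ in $M$ is spanned by elements of $V$. On $M$ we have $qF_iE_i=(1+q^2)\widetilde F_i\widetilde E_i$. Hence
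\[
q-T_i=F_iE_i=\xi p_i+x_i,
\]
where $p_i$ and $x_i$ are endomorphisms of $V$, and $p_i$ is the idempotent obtained by reducing $\widetilde F_i\widetilde E_i$ modulo $q$. The operator $F_iE_i$ has the same image as $p_i$ and acts on it as $\xi$. So $p_ix_i=x_i$ and $x_ip_i=0$. Conjugating by $\omega$ gives the same description of $T_0$.

A crystal lattice for $U_q(\mathfrak{sl}_N)$ is a direct sum of the standard lattices of irreducible modules \cite[Section 2.6]{K91}. So $p_1,\dots,p_{n-1}$ are diagonal in a suitable basis of $\C\otimes V$. Since $n\ge3$, any two of the $p_i$ can be rotated into this list, and so all the $p_i$ commute. Choose a $k$-basis of $V$ consisting of common eigenvectors, and put $\tau(v)=\{\,i\mid p_iv=v\,\}$.

We now have \eqref{wg}, except that the coefficient of $v'$ in $x_iv$ might depend on $i\in\tau(v')\setminus\tau(v)$. Let $i$ and $j$ both lie in this set, and write $C_i=q-T_i$. The braid relation is either $C_iC_j=C_jC_i$ or $C_iC_jC_i-C_i=C_jC_iC_j-C_j$. Comparing the coefficients of $\xi$ in the first case, or of $\xi^2$ in the second, in the $(v',v)$ entry shows that $x_i$ and $x_j$ have the same entry there.
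\end{proof}

Suppose now that $M$ satisfies the conditions of Theorem~\ref{main}. By (Q4) and Theorem~\ref{exist}, the module $\F(M)$ becomes isomorphic to a based module over $\K$, and hence is isomorphic to it over $K$. We may take $k=\Z$ when the $Q_\lambda$ satisfy the additional hypothesis of the theorem. Proposition~\ref{tograph} provides the $W$-graph, and the proof of Theorem~\ref{main} is complete.

\section{Kashiwara's conjecture}\label{good}

An irreducible $U$-module over $\Q(q)$ is \emph{good} \cite{K02} if it has a bar involution, a crystal base whose crystal is simple, and a global basis. Such a module is absolutely irreducible, its crystal is connected \cite{AK}, and it is based over $\C$. By Theorem~\ref{necessary} and Proposition~\ref{istame}, it becomes isomorphic over $\K$ to a tensor product $M(z)$ with $\val z\in\Pi$. The $z_k$ need not have valuation zero, so the tensor product rule for crystal bases does not apply directly.

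\begin{lem}\label{interior}
The parameters of a good module satisfy $|\val z_k|<1$.
\end{lem}

\begin{proof}
By symmetry it suffices to exclude $\val z_k=-1$. Let $j=j_k$. Since $\val z\in\Pi$, the class of $k$ would contain another index. So the eigenvalue used in \eqref{ineq} occurs on the $j$-th edge in a weight $\mu$ with $0\le\langle\mu,\alpha_j\rangle<\langle\lambda,\alpha_j\rangle$. It is an eigenvalue of the operator $S_0S_1$ of the edge, and it has valuation zero.

Modulo $q$, each $S_i$ interchanges the ends of the strings of the crystal and kills all other elements. Since $S_0S_1$ is not nilpotent modulo $q$, some crystal element $b$ of weight $\mu$ is periodic under it. Following this orbit in both directions, we find for each real root $\beta$ with classical part $\pm\alpha_j$ a Weyl group element $x$ such that $x\beta$ is a simple root $\alpha_i$ and $xb$ is at an end of its $i$-string.

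We claim that $b$ is extremal. Let $y$ be a Weyl group element, let $i'\in I$, and put $\beta=y^{-1}\alpha_{i'}$. If the classical part of $\beta$ is not $\pm\alpha_j$, then $yb$ is at an end of its $i'$-string, because $\mu$ is a weight of the edge. Otherwise choose $x$ and $i$ as above. Then $w=yx^{-1}$ takes $\alpha_i$ to $\alpha_{i'}$, and so $\T_w$ conjugates $E_i,F_i$ to $E_{i'},F_{i'}$ \cite[Chapter 40]{Lbook}. Moreover, no inversion of $w$ has the form $\pm\alpha_i+r\delta$. So, starting from the weight $x\mu$, every factor of $\T_w$ acts on ends of strings, and a scalar multiple of $\T_w$ induces the action of $w$ on the crystal. Therefore $yb$ is again at an end of its $i'$-string.

This proves the claim. Since $|\mu|<|\lambda|$, it contradicts the simplicity of the crystal.
\end{proof}

\begin{thr}
In types $A$ and $D$, the crystal of every good module is isomorphic to a tensor product of Kirillov--Reshetikhin crystals $B^{j,b}$.
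\end{thr}

\begin{proof}
Let $B'$ be the crystal of the good module $M(z)$, and let $B=\bigotimes_kB^{j_k,b_k}$. Both crystals are connected, and their Kashiwara operators are mutually inverse partial bijections. It therefore suffices to show that a word $x$ fixes the highest element of $B$ if and only if it fixes the highest element of $B'$.

Write $\langle x\rangle=\sum_\gamma a_\gamma z^\gamma$. With the $z_k$ regarded as indeterminates, the tensor product rule shows that $\langle x\rangle$ is congruent modulo $q$ to a signed monomial if $x$ fixes the highest element of $B$, and to zero otherwise. So exactly one $a_\gamma$ has valuation zero in the first case, and none in the second.

By Lemmas \ref{unitary} and~\ref{max}, each affine function $c\mapsto\val a_\gamma+\gamma\cdot c$ is nonnegative on $\Pi$. If it vanishes at one point in the relative interior of $\Pi$, then it vanishes on all of $\Pi$. Both $0$ and $\val z$ lie in the relative interior, by Lemma~\ref{interior}. So the term $a_\gamma z^\gamma$ has valuation zero at our point if and only if $\val a_\gamma=0$. Hence $x$ fixes the highest element of $B$ if and only if $\val\langle x\rangle(z)=0$, and this is the condition for $x$ to fix the highest element of $B'$.
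\end{proof}

\begin{rem}
The restriction to types $A$ and $D$ enters only through (Q3). The same proof applies in type $E$ to any good module whose Kirillov--Reshetikhin factors satisfy (Q3).
\end{rem}

\end{document}
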